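\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{main}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\wA}{\widehat A}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
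\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Hodge isometries and Brauer classes]{Hodge isometries and Brauer classes via deformation quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The purpose of this paper is to construct algebraic cycles with the help of the Riemann-Roch theorem of Bressler, Nest and Tsygan \cite{BNT}. We work with hyper-K\"ahler manifolds, that is, simply connected compact K\"ahler manifolds whose space of holomorphic $2$-forms is spanned by a symplectic form. We denote the dimension by $2d$ and the Beauville-Bogomolov form on $H^2$ by $q$. The deformation type is arbitrary, except that we need $b_2\geq 6$. All known examples have $b_2\geq 7$.

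\begin{main}\label{thm:isom}
Let $X$ and $X'$ be deformation equivalent projective hyper-K\"ahler manifolds with $b_2\geq 6$. Every Hodge isometry $H^2(X,\Q)\to H^2(X',\Q)$ is induced by an algebraic cycle on $X\times X'$. The cycle can be chosen to be an isomorphism of homological motives.
\end{main}

This case of the Hodge conjecture goes back to a question of Shafarevich about K3 surfaces. After the work of Mukai and Nikulin, that question was settled by Buskin \cite{Bu} and by Huybrechts \cite{H2}. Markman \cite{M} proved the algebraicity of Hodge isometries for $K3^{[n]}$ type.

Our second result concerns the period-index problem. The period of a Brauer class is its order. The index is the degree of the division algebra which represents it over the function field.

\begin{main}\label{thm:index}
Let $X$ be a projective hyper-K\"ahler manifold of dimension $2d$ with $b_2\geq 6$. There is an integer $N>0$ such that, for $\alpha\in\Br(X)$ of period prime to $N$,
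\[
\ind(\alpha)=\per(\alpha)^d
\]
whenever the Picard number of $X$ is at least two or $\per(\alpha)$ is squarefree. For the remaining classes of period prime to $N$ one has $\per(\alpha)^d\mid\ind(\alpha)\mid\per(\alpha)^{2d}$.
\end{main}

For surfaces period and index agree \cite{dJ}. Huybrechts \cite{H3} proposed the bound $\ind\mid\per^d$ for hyper-K\"ahler manifolds, and proved it away from finitely many primes for Lagrangian fibrations and Hilbert schemes. For $K3^{[n]}$ type it is known for most classes by \cite{HMSYZ} and \cite{BH}. The latter paper also shows that the exponent $d$ cannot be lowered.

Both theorems are deduced from the following one.

\begin{main}\label{thm:FM}
Let $(X,h)$ be a polarized hyper-K\"ahler manifold with $b_2\geq6$. There are two families $Y_1,Y_2$ of polarized deformations of $(X,h)$ over a smooth connected variety $U$, both universal at every point, and a twisted perfect complex of nonzero rank on $Y_1\times_UY_2$ which induces on every fibre an equivalence of twisted derived categories.
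\end{main}

Kernels of nonzero rank were constructed in \cite{M} for $K3^{[n]}$ type, and recently for $OG10$ type \cite{HS} and generalized Kummer type \cite{DWZ}. These constructions use the geometry of the deformation type in question. Ours uses only the symplectic form. Its ingredients are
\begin{itemize}
\item the Riemann-Roch theorem for symplectic deformations;
\item the centre of a quantization in mixed characteristic;
\item foliations on surfaces in characteristic $p$.
\end{itemize}

In Section \ref{sec:DQ} we quantize a hyper-K\"ahler manifold together with a set of line bundles which generates its derived category. The generators make the quantizations algebraic: they are parametrized by a variety $M$, in which the commutative deformations form a divisor $B$. The Riemann-Roch theorem identifies $M$ locally with a quadric. If $M$ is a surface, the rulings of the quadric give two foliations on it.

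In Section \ref{sec:Frob} we find, for each large prime $p$, a divisor in $M$ along which the quantization is an Azumaya algebra of degree $p^d$ on another hyper-K\"ahler variety. The model is the quantum torus at a $p$-th root of unity. Quantizations with a large centre in characteristic $p$ were studied by Bezrukavnikov and Kaledin \cite{BK2}, who raised the problem of treating projective varieties and mixed characteristic; see also \cite{BKV}. For suitable $p$, the reduction of our divisor contains a leaf of each foliation through every supersingular point of $B$. These leaves are analogous to the twistor lines of \cite{BL}.

The number of supersingular points grows like $p$. We show in Section \ref{sec:FM} that the leaves of one of the foliations lie on $o(p)$ algebraic curves. Hence two of them lie on the same curve, and the category at its generic point is a twisted derived category in two different ways. We lift this coincidence to characteristic zero, which proves Theorem \ref{thm:FM}.

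Theorems \ref{thm:isom} and \ref{thm:index} are proved in Sections \ref{sec:isom} and \ref{sec:index}. The reduction to reflections follows \cite{Bu}, \cite{H2}, \cite{M}, and the use of deformed kernels to bound the index follows \cite{HMSYZ}. The facts about twisted complexes and the Looijenga-Lunts-Verbitsky algebra that we need are collected in the Appendix.

\section{Deformation quantization of hyper-K\"ahler manifolds}\label{sec:DQ}

Fix $(X,h)$ as in Theorem \ref{thm:FM}. Put $\Lambda=H^2(X,\Z)$ and $\wA=\Td(X)^{1/2}$. By \cite{NW} there are positive rational numbers $c,\rho$ such that
\begin{equation}\label{eq:NW}
\int_X\wA\,e^\lambda=c\,(q(\lambda)+\rho)^d,\qquad\lambda\in\Lambda_\C .
\end{equation}

\subsection{The commutative families}
The space $h^\perp\subset\Lambda_\Q$ has signature $(2,b_2-3)$ and is isotropic by Meyer's theorem. Choose rational subspaces $T_2\subset T_3\subset h^\perp$ of signatures $(2,1)$ and $(2,2)$, with $T_2$ isotropic. For $n=2,3$ put $P_n=\Lambda\cap T_n^\perp$. Both lattices contain $h$ and have rank at least two.

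After moving $T_n$ by a rational isometry of $h^\perp$, we can find a polarized deformation $X_0$ of $X$ whose period is very general in $T_2\otimes\C$. Let $B_2\subset B_3$ be smooth varieties, of dimensions $1$ and $2$, which carry a family $\cX$ containing $X_0$, such that $B_n$ is everywhere universal for deformations preserving $P_n$. We replace $B_n$ by \'etale neighbourhoods of the base point whenever convenient. For a fibre $Y$ over $B_n$ we write $L_\delta$ for the line bundle of class $\delta\in P_n$, and $T_n(Y)\subset H^2_{dR}(Y)$ for the orthogonal complement of $P_n$.

Since $SO(T_2)=PGL_2$, we may assume that $B_2$ is \'etale over the base of the Legendre family $E$ and that
\begin{equation}\label{eq:ell}
T_2\cong\Sym^2H^1(E)
\end{equation}
as variations of rational Hodge structure on $B_2$. Let
\[
j:B_3\longrightarrow\{\text{periods orthogonal to }h\}/O(\Lambda,h)
\]
be the period map. It is a quasi-finite morphism of algebraic varieties.

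\subsection{A generating set of line bundles}
For a line bundle $L$ let $C_L$ be the cone of the morphism of functors $\mathbf R\!\Hom(L,-)\otimes L\to\mathrm{id}$.

\begin{lemma}\label{lem:gen}
There are an integer $D>\rho$ and finite sets $I_3\subset I_2$, $I_n\subset P_n$, with the following properties.
\begin{enumerate}
\item $I_n=-I_n$ spans $P_n\otimes\Q$. For $\delta,\delta'\in I_n$ one has $q(\delta)=-D$ and $q(\delta,\delta')\neq\rho-D$.
\item The number $\Delta=-\det(T_2)(D-\rho)$ is not a square in $\Q$.
\item For some $\delta_0,\dots,\delta_{4d}\in I_3$ the morphism $\mathrm{id}\to C_{L_{\delta_0}}\cdots C_{L_{\delta_{4d}}}$ is zero as a morphism of kernels on $X_0\times X_0$. In particular the $L_\delta$, $\delta\in I_3$, generate $D(X_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v\in P_3\cap h^\perp$, $v\neq0$. Near $v$, the chords of the conic $q=q(v)$ in the plane $\langle v,h\rangle$ are almost parallel to $h$. So the conic has rational points $x_0,\dots,x_{4d}$ with all $x_{i+1}-x_i$ ample. Add further rational points of the quadrics $q=q(v)$ in $P_3\otimes\Q$ and $P_2\otimes\Q$ to obtain symmetric spanning sets. Clear denominators and then multiply by a large integer $m$. Now (1) holds. The number $\Delta$ is a quadratic polynomial in $m$ with distinct roots, so (2) holds for infinitely many $m$.

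The kernel of $C_L$ is $\mathcal I\otimes(L^{-1}\boxtimes L)[1]$, where $\mathcal I$ is the ideal of the diagonal. The sheaf $\mathcal I$ is flat over either factor. Up to line bundles on the outer factors, the composite kernel in (3) is therefore the direct image from $X_0^{4d+2}$ of a fixed sheaf twisted by the $m$-th power of a relatively ample bundle, shifted by $4d+1$. For large $m$ it is a sheaf placed in degree $-4d-1$. Since $\Ext^{4d+1}$ between sheaves on $X_0\times X_0$ vanishes, (3) follows.
\end{proof}

\subsection{Categories and sheaves of algebras}
Let $Y$ be a fibre over $B_n$, or later its reduction modulo a large prime. Let $A_Y$ be the full dg subcategory of $D(Y)$ with objects $L_\delta$, $\delta\in I_n$. Let $\cA_Y=\mathcal End(\bigoplus L_\delta)$, with its idempotents $e_\delta$. Deformations are required to keep the objects, respectively the idempotents. Since $H^1(\cO_Y)=0$, the first order deformations of $A_Y$ form the kernel of
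\[
HH^2(Y)\longrightarrow\textstyle\bigoplus_\delta\Ext^2(L_\delta,L_\delta).
\]

\begin{lemma}[cf.\ \cite{LV}]\label{lem:loc}
Over any Artinian local ring, $\mathbf R\Gamma$ identifies flat deformations of $\cA_Y$ with deformations of $A_Y$.
\end{lemma}

\begin{proof}
For an affine open $V\subset Y$, the map $A_Y\to\cA_Y(V)$ induces the localization $D_{qc}(Y)\to D_{qc}(V)$. Hence $\cA_Y(V)\otimes^{\mathbf L}_{A_Y}\cA_Y(V)=\cA_Y(V)$. In other words, the relative cotangent complex, in the sense of associative algebras, is zero. Given a deformation $A$ of $A_Y$, the map therefore lifts to a map $A\to\cA(V)$, uniquely up to a contractible space of choices. The algebras $\cA(V)$ are flat and concentrated in degree zero, they form a sheaf, and $A=\mathbf R\Gamma(\cA)$. All of this can be checked modulo the maximal ideal. By uniqueness the two constructions are mutually inverse.
\end{proof}

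\subsection{The Riemann-Roch theorem and the period map}
For a formal deformation over a complete local $\C$-algebra, the Gauss-Manin connection \cite{Ge} trivializes periodic cyclic homology. Its horizontal sections are identified with $H^\bullet(X_0,\C)$ by Goodwillie's theorem. The image of $HC^-_{2d}=HH_{2d}$ is a line $\sigma$, which deforms $H^0(\Omega^{2d})$. This defines the \emph{period map} to $\bP H^\bullet(X_0,\C)$. Its differential is the action of $HH^2$ on $\sigma$, so it is injective on $HH^2$.

We use the Riemann-Roch theorem in the following form.

\begin{thm}[\cite{BNT}]\label{thm:BNT}
Consider a symplectic deformation quantization of $X_0$ over $\C[[t]]$, with characteristic class $\theta\in t^{-1}H^2(X_0,\C)[[t]]$. The trace density is a $\C[[t]]$-linear map from its periodic cyclic homology to $H^\bullet(X_0,\C)((t))$. It sends the image of $HC^-_i$ to $H^{\leq 2d-i}$, and it sends the horizontal section with initial value $a$ to $a\,\wA\,e^\theta$.
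\end{thm}

The $\wA$-class of \cite{BNT} has one factor for each pair of opposite Chern roots, so it is our $\Td^{1/2}$.

\begin{prop}\label{prop:hull}
The versal deformation of $A_{X_0}$ has a smooth base of dimension $n$. The period map identifies this base with a formal neighbourhood in a smooth quadric, embedded in $\bP H^\bullet(X_0,\C)$ by the linear system $|\cO(d)|$.
\end{prop}

\begin{proof}
Fix $\delta_0\in I_n$ and let $\mathcal S$ be the base of the versal deformation of the sheaf of algebras $\cO_{X_0}=\mathcal End(L_{\delta_0})$. Its tangent space $H^1(\Theta)\oplus H^0(\bigwedge^2\Theta)$ has dimension $b_2-1$. Call an arc in $\mathcal S$ symplectic if its tangent vector has a nonzero bivector component. We absorb $\delta_0$ into $\theta$, so that the module given by $L_\delta$ has Chern character $e^\delta$.

By Theorem \ref{thm:BNT}, along a symplectic arc $\sigma$ is spanned by $\wA^{-1}e^{-\theta}$. By \ref{app:LLV} the period therefore lies on a copy of the quadric $\widetilde Q$ which compactifies $\Lambda_\C$, embedded by $|\cO(d)|$. If $L_\delta$ extends along the arc, then its Chern character is horizontal and comes from $HC^-_0$. So $\int\wA e^{\theta+\delta}=0$, and \eqref{eq:NW} gives
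\begin{equation}\label{eq:anomaly}
q(\theta+\delta)=-\rho .
\end{equation}
This equation defines a smooth hyperplane section $Q_\delta$ of $\widetilde Q$, of dimension $b_2-1$.

In particular the periods of all symplectic arcs lie on $Q_{\delta_0}$. By \cite[Theorem 1.8]{BK1}, the components of $\theta$ of types $(2,0)$ and $(1,1)$ can be prescribed arbitrarily, subject only to the polar part being $\omega/t$. So these periods are dense in the completion of $Q_{\delta_0}$. It follows that $\mathcal S$ is smooth and that the period map identifies it with this completion.

For $\delta\neq\delta_0$, the locus in $\mathcal S$ over which $L_\delta$ extends is given by one equation, because $h^{0,1}=0$ and $h^{0,2}=1$. The equation has a nonzero linear term on $H^1(\Theta)$. So the locus is a smooth hypersurface in which symplectic arcs are dense, and by \eqref{eq:anomaly} it is cut out by $Q_\delta$. By Lemma \ref{lem:gen}(1), the intersection of all the $Q_\delta$ is the projective closure of $\{\theta\in T_n\otimes\C:\ q(\theta)=D-\rho\}$. It remains to apply Lemma \ref{lem:loc}.
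\end{proof}

\subsection{Algebraization}

\begin{prop}\label{prop:M}
There are smooth connected affine varieties $M_n$ of dimension $n$, each carrying a family $A$ of smooth and proper dg categories with objects indexed by $I_n$, and maps $B_2\to M_2\to M_3$, with the following properties.
\begin{enumerate}
\item The family on $M_2$ restricts to the family $A_Y$ on $B_2$, and its subcategory on $I_3$ is pulled back from $M_3$. At every point of $M_n$ the tangent space is the space of first order deformations of $A$. In particular it embeds in $HH^2(A)$.
\item There is a flat orthogonal bundle $V$ of rank $n+2$ on $M_n$, with an isotropic line $\sigma$, such that $\nabla\sigma$ identifies the tangent bundle with $\Hom(\sigma,\sigma^\perp/\sigma)$. A tangent vector $\xi$ is isotropic if and only if $\xi^{2d}=0$ in $HH^{4d}(A)$.
\item Let $K_0\subset K$ be fields of characteristic zero, with $M_n$ defined over $K_0$. Suppose that at a $K$-point of $M_n$ one has $\mathrm{Perf}(A)\cong D(Y,\alpha)$, where $Y$ is pulled back from the generic fibre of a locally universal $P_n$-polarized family over $K_0$. Then the quadric of $T_n(Y)$ is a hyperplane section of the quadric of $V$. This identification matches the Hodge line with $\sigma$, and is horizontal for all $K_0$-derivations of $K$.
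\end{enumerate}
\end{prop}

\begin{proof}
(1) The limit of the versal deformation is a proper dg category $A$ over a power series ring. The morphism in Lemma \ref{lem:gen}(3) makes sense for $A$. It lies in the degree zero cohomology of a complete complex whose reduction has no cohomology in that degree, so it vanishes. Hence the diagonal bimodule is a retract of a perfect one, and $A$ is smooth.

Smooth and proper dg algebras, their perfect modules and their isomorphisms are of finite presentation over the base \cite{Toe}. Artin approximation gives a family over an \'etale neighbourhood of the origin in $\mathbb A^n$ which agrees with $A$ to first order, and is therefore versal. The two maps are obtained in the same way. The Kodaira-Spencer map stays injective near the base point because $HH^1(X_0)=0$. It stays bijective by semicontinuity.

(2) Periodic cyclic homology is a flat bundle on $M_n$. The polynomial relations satisfied by the germ of the period map form horizontal algebraic subbundles of the symmetric powers of its dual. By Proposition \ref{prop:hull} they cut out a flat bundle of smooth quadrics. \'Etale locally this is the quadric bundle of a flat orthogonal bundle $V$.

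The graded pieces of the Hodge filtration are the $HH_i$ \cite{Kal}, and $\nabla_\xi$ acts on them by the cap product with $\xi$ \cite{Ge}. Along a line of the quadric the period map is polynomial of degree $d$. So $\xi^{d+1}$ kills $HH_{2d}$ if $\xi$ is isotropic. Near the base point $HH_\bullet$ is freely generated over $HH^\bullet$ by $HH_{2d}$, and so $\xi^{d+1}=0$. Hence the form $\xi\mapsto\xi^{2d}$ vanishes to order $d$ on the isotropic cone. It is nonzero at the base point. After shrinking $M_n$ it is therefore a unit times the $d$-th power of the quadratic form.

(3) In characteristic zero the cyclic homology of $(Y,\alpha)$ is that of $Y$, by a functor which is linear over the base \cite{TV}. So the periodic cyclic homology of $A$ is $H^\bullet_{dR}(Y)$ with its Gauss-Manin connection, and $\sigma$ is spanned by $\omega^d$. The relations satisfied by $\omega^d$ and its derivatives cut out the quadric of $T_n(Y)$, embedded by $|\cO(d)|$. This quadric therefore lies in the quadric of $V$, and $\cO(1)$ restricts to $\cO(1)$. An irreducible divisor of degree two on a smooth quadric is a hyperplane section.
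\end{proof}

For $n=2$ we may assume that the quadric bundle is a product $H_1\times H_2$ of flat $\bP^1$-bundles, and we write $\sigma=(s_1,s_2)$. The isotropic directions on $M_2$ form the two foliations
\[
\cF_1=\ker\nabla s_2,\qquad\cF_2=\ker\nabla s_1 .
\]
In the situation of (3), each $(H_i,s_i)$ is isomorphic to the conic of $T_2(Y)$. By \eqref{eq:ell} it is then isomorphic to $\bP H^1_{dR}(E)$ with its Hodge line. This applies in particular along $B_2$, which is transversal to both foliations.

\subsection{Reduction modulo $p$}\label{ss:red}
All these data are defined over a finitely generated subring $\Sigma\subset\C$, which we localize whenever necessary. For a large prime $p$ put $k=\overline{\F}_p$ and $W=W(k)$. Choose an embedding $\Sigma\to W$ and extend scalars along it. We write $B_n'$ for the twist of $B_n$ by the Frobenius automorphism of $W$.

We may assume that generation by the $L_\delta$, Proposition \ref{prop:M}(1),(2), the local Torelli theorem, the Hodge numbers and the equality $\End(\Theta)=k$ persist modulo $p$. We also assume that $p>2d+5$, and that $p$ is prime to the constants, discriminants and indices introduced so far and to the torsion of $H^\bullet(X,\Z)$.

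Let $C$ be the Cartier operator. The Hasse invariant of $\cX$ is defined by $C(\omega)=\Ha\cdot\,\omega^{(1)}$. By Katz's theorem \cite{Ka}, the two steps of the conjugate filtration of $H^2_{dR}$ over $B_2$ are the image and the kernel of the square of the $p$-curvature. They can therefore be computed from \eqref{eq:ell}. We find that $\Ha$ is a unit times the square of the Hasse invariant of $E$. Thus $\Ha$ has only double zeros on $B_2$, and there are at least $p/2-O(1)$ of them. We call them supersingular points.

At a supersingular point the conjugate line equals the Hodge line. Moreover $H^2_{cris}$ is pure of slope one there, because $T_2$ is self-dual of rank three and has no slope zero.

\section{The centre of a quantization in mixed characteristic}\label{sec:Frob}

\subsection{The quantum Frobenius map}
Let $x\in B_2(k)$, with fibre $X_x$, and let $R$ be the completed local ring of $M_n$ at the image of $x$. It is a power series ring over $W$, and it is the base of the versal deformation of $A_{X_x}$. By Lemma \ref{lem:loc} we have $A=\mathbf R\Gamma(\cA)$ for a sheaf of algebras $\cA$ on $X_x$ which is complete and flat over $R$.

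Put $\cB=e_\delta\cA e_\delta$ for some $\delta$. This is a deformation of $\cO_{X_x}$. The locus where it is commutative is the completion of $B_n$, so it is given by the vanishing of one coordinate $\hbar$. The bracket $\{f,f'\}=[f,f']/\hbar$ reduces to the bracket of a symplectic form modulo the maximal ideal $\m$. By the Poisson centre of $\cB/J\cB$ we mean the sheaf of all $f$ with $\{f,-\}=0$.

\begin{thm}\label{thm:centre}
There is an element $g\in R$ with the following properties, where $R'=R/(g)$.
\begin{enumerate}
\item Modulo $\hbar$, $g$ is a unit times $p$. Modulo $p$ one has $g=\hbar^{p-1}g'$, and $g'$ restricts to a unit times $\Ha$ on $\{\hbar=0\}$. In particular $R'$ is regular and flat over $W$.
\item Over $R'$ the Poisson centre defines a smooth projective deformation $\cY$ of $X_x^{(1)}$, and $e_\delta\cA e_{\delta'}$ is a vector bundle on $\cY$ which deforms $\Fr_*L_{\delta-\delta'}$. Where $\hbar\neq0$, $\cA$ is an Azumaya algebra, and $\mathrm{Perf}(A)=D(\cY,\alpha)$ for its Brauer class $\alpha$.
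\item The family $\cY$ is induced by a dominant map $\Spec R'\to B'_n$.
\end{enumerate}
The element $g$ for $n=3$ restricts to the one for $n=2$, up to a unit.
\end{thm}

\begin{proof}
On an affine open set with \'etale coordinates, lift the coordinates to sections $y_i$ of $\cB$ and consider
\[
\partial:\cB\to\cB^{2d},\qquad f\mapsto(\{f,y_i\})_i .
\]
Modulo any ideal of $R$, the kernel of $\partial$ is the Poisson centre. Modulo $\m$ it is $\cO^p$. Write $\partial$ as the direct sum of an isomorphism and a map $\partial'$ of topologically free modules which vanishes modulo $\m$. Let $J$ be the ideal generated by the matrix entries of the maps $\partial'$ for all such open sets. It is the smallest ideal modulo which all local sections of $\cO^p$ lift to the Poisson centre. Its formation commutes with base change, and the Poisson centre is flat over $R/J$.

We claim that $J$ is principal. For $f\in\cO^p$ choose a lift $\tilde f$ which is Poisson central modulo $J$. Modulo $\m J$, the derivation $\{\tilde f,-\}$ is a symplectic vector field on $X_x$ with coefficients in $J/\m J$. Another choice of $\tilde f$ changes it by a Hamiltonian field. By the Cartier isomorphism we obtain a globally defined derivation
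\[
\cO_{X_x^{(1)}}\longrightarrow\Omega^1_{X_x^{(1)}}\otimes J/\m J .
\]
Since $\End(\Omega^1)=k$, it equals $d\otimes g$ for some $g\in J$. Hence every $f$ lifts to the Poisson centre modulo $(g)+\m J$. By minimality and Nakayama's lemma, $J=(g)$.

(1) Modulo $\hbar$ one has $\{f^p,-\}=pf^{p-1}\{f,-\}$, and $f^{p-1}df$ is not exact if $f$ is a coordinate. This gives the first assertion. Modulo $p$ one has $\{f^p,-\}=\hbar^{p-1}\xi^p$, where $\xi=\{f,-\}$. So $\partial'$ is divisible by $\hbar^{p-1}$, and the quotient is given modulo $\hbar$ by the class of $\xi^p$ modulo Hamiltonian fields. The standard identity
\[
C(\iota_{\xi^p}\omega-L_\xi^{p-1}\iota_\xi\omega)=\iota_{\xi^{(1)}}C(\omega)
\]
(see \cite[\S2]{BK2}) shows that this class is $\Ha\cdot\,df^{(1)}$. This gives the second assertion.

(2) The Poisson centre defines a smooth formal deformation $\cY$ of $X_x^{(1)}$. It is central in $\cB$, hence in $\cA$. The sheaves $e_\delta\cA e_{\delta'}$ are locally free over it, since they are flat over $R'$ and their reductions are locally free. Taking determinants, we see that the $p^{2d-1}$-th power of $L^{(1)}_{\delta-\delta'}$ extends to $\cY$. Some $\delta-\delta'$ is ample, so $\cY$ and $\cA$ are algebraic.

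The operators $\{f,-\}$ and the multiplication operators generate $\mathcal End_{\cO_\cY}(\cB)$, because vector fields and functions generate $\mathcal End_{\cO^p}(\cO)$. When $\hbar$ is invertible these operators lie in the image of $\cB\otimes\cB^{op}$. So $\cB$, and with it $\cA$, is an Azumaya algebra.

For every $i$ the $A$-module $\mathbf R\Gamma(\cA(i))$ is perfect, since $A$ is smooth. The evaluation map $\mathbf R\Gamma(\cA(i))\otimes_A\cA\to\cA(i)$ is an isomorphism on the closed fibre, hence everywhere. Thus $\cA$ generates the category of perfect $\cA$-modules.

(3) We must extend $L=L^{(1)}_{\delta-\delta'}$ itself. Modulo $(p,\hbar^2)$, the map $f\mapsto f^p$ is multiplicative and takes values in the Poisson centre. Apply it to the transition functions of the $\cB$-module $e_\delta\cA e_{\delta'}$. This extends $L$ modulo $(p,\hbar^2)$.

Let $O$ be the completed local ring of $R'$ at the prime $(\hbar)$. By (1), $\hbar$ is a uniformizer of $O$ and $p$ has valuation $p-1$. The logarithm therefore identifies $1+\hbar^2\cO$ with $\hbar^2\cO$. So the obstruction to extending $L$ over $O$ lies in $H^2(\cY_O,\cO)$, and it is additive in $L$. This group is torsion free and a power of $L$ extends. Hence $L$ extends over $O$.

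The Picard scheme of $\cY$ is unramified over $R'$, so its component through $L$ is a closed subscheme of $\Spec R'$. It contains $\Spec O$, and $R'$ is a domain. So $L$ extends over $R'$, and $\cY$ is pulled back from $B'_n$. The classifying map is dominant because it is the Frobenius map on $\{\hbar=0\}$.
\end{proof}

\subsection{Characteristic classes}
Let $Y$ be the fibre of $\cY$ at a geometric point of characteristic zero. By (3) we may regard it as a complex fibre of $\cX$. By (1) and (2) we have $\cA=\mathcal End(\bigoplus G_\delta)$ on $Y$, where the $G_\delta$ are $\alpha$-twisted bundles of rank $p^d$.

The space $\Ext^2(G_\delta,G_\delta)$ is one-dimensional by semicontinuity. The Grothendieck-Riemann-Roch theorem for $\Fr$ and specialization give
\begin{equation}\label{eq:chern}
c_1(G_\delta\otimes G_{\delta'}^\vee)=p^{2d-1}(\delta-\delta'),\qquad
\ch_2(\mathcal End\,G_\delta)=p^{2d}(p^{-2}-1)\Td_2 .
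\end{equation}
So Lemma \ref{lem:atomic} applies to $G_\delta$, with $\epsilon=1/p$.

\begin{lemma}\label{lem:a}
The class $\alpha$ on $Y$ is topologically trivial and killed by $p$. There is a Galois invariant class $a\in H^2(Y,\mu_p)$ orthogonal to $P_n$ with $q(a)=D-\rho$.
\end{lemma}

\begin{proof}
The class $\alpha$ is killed by $p^d$ and $H^3(Y,\Z)$ has no $p$-torsion. So the $G_\delta$ can be regarded as ordinary topological bundles. Put $b_\delta=c_1(G_\delta)/p^d$. The polynomial
\[
\int\ch(G_\delta)\wA e^\lambda=c\,\bigl(p\,q(\lambda+b_\delta)+\rho/p\bigr)^d
\]
has $p$-integral coefficients, because $p$ is large. Therefore $a_\delta=pb_\delta$ is integral and $q(a_\delta)\equiv-\rho\pmod p$. The class of $\mathcal End\,G_\delta$ in $H^2(Y,\mu_{p^d})$ is $\pm p^{d-1}a_\delta$. So it is killed by $p$, and $a_\delta\bmod p$ is Galois invariant. By \eqref{eq:chern}, $a=a_\delta-\delta$ does not depend on $\delta$. The congruences $q(a\pm\delta)\equiv-\rho$ give the result.
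\end{proof}

\subsection{Supersingular leaves}
From now on we assume that $\Delta$ is not a square modulo $p$. There are infinitely many such primes by Lemma \ref{lem:gen}(2).

\begin{prop}\label{prop:leaves}
Let $n=2$ and let $x$ be supersingular. The curve $\{p=g'=0\}$ is reduced and has two smooth branches $Z_1(x)$ and $Z_2(x)$, where $Z_i(x)$ is a leaf of $\cF_i$. On $Z_i(x)$ the function $\hbar$ is not identically zero, the family $\cY$ is constant, and the $p$-curvature of $H_i|_{Z_i(x)}$ vanishes.
\end{prop}

\begin{proof}
The curve meets $\{\hbar=0\}$ with multiplicity two. Let $Z$ be one of its branches, and let $O$ be the strict henselization of $R'$ at the generic point of $Z$. Then $\hbar$ is a unit in $O$, and $p$ has valuation at most two.

By \eqref{eq:ell}, the conic of $T_2\otimes\F_p$ is isomorphic to $\bP(E[p])$ over the geometric generic fibre of $B'_2$. The isomorphism is unique, since the monodromy contains $PSL_2(\F_p)$. So it is Galois equivariant. By Lemma \ref{lem:a} and the choice of $p$, the plane $a^\perp\subset T_2\otimes\F_p$ is anisotropic. Hence the Galois group of $\operatorname{Frac}O$ acts on $\bP(E[p])$ through the normalizer of a nonsplit torus. In this group the stabilizer of a point has order two.

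If $E$ had ordinary reduction over $O$, the Galois group would fix the point $\mu_p$, and its image would have order at least $(p-1)/2$. Hence the reduction is supersingular. So $Z$ maps to a point of $B'_2$, and $\cY$ is constant on $Z$.

Only the Brauer class varies along $Z$. So the tangent vector $\xi$ at the generic point of $Z$ lies in the image of $H^2(\cO)$ in $HH^2$. Then $\xi^{d+1}=0$, and $\xi$ is isotropic. Thus $Z$ is a leaf of one of the foliations, say of $\cF_1$.

Since $I_2=-I_2$, passing to the opposite algebra induces an automorphism of $R$. It preserves $(g)$ and the condition $\xi^{2d}=0$. On the tangent space at $x$ it fixes the tangent line to $B_2$ and changes the sign of the bivector component. It therefore exchanges the two foliations. So there is a second branch, which is a leaf of $\cF_2$. Since the total intersection number with $\{\hbar=0\}$ is two, both branches are smooth and reduced. In particular $p$ is a uniformizer of $O$, and $\xi$ lifts to a $W$-derivation $\partial$ of $O$.

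We have $p\alpha=0$ on $\cY_O$. Indeed, the proof of Lemma \ref{lem:a} shows that on the generic fibre $p\alpha$ comes from $\Br(\operatorname{Frac}O)$. It vanishes along a section because $\Br(O)=0$, and $\cY_O$ is regular.

Let $u$ be a coordinate on $B'_2$ at $x^{(1)}$, and write $u=pt$ in $O$. We claim that $\partial t$ is a unit. Otherwise the two maps $\mathrm{id}$ and $\mathrm{id}+\varepsilon\partial$ from $O/p^2$ to $(O/p^2)[\varepsilon]$ give the same pullback of $\cY$. The two pullbacks of $\alpha$ then differ by an element of $H^2(\cY_{O/p^2},\cO)\cong O/p^2$ which is killed by $p$. This element vanishes modulo $p$. So $\xi=0$ in $HH^2$, contrary to Proposition \ref{prop:M}(1).

Since $u\in pO$, the horizontal sections of $H^1_{dR}(E)$ converge over the completion of $O$. In a suitable horizontal basis the Hodge line has a coordinate $\tau\equiv u\pmod{p^2}$. By Proposition \ref{prop:M}(3), over the fraction field $(H_1,s_1)$ is the trivial flat $\bP^1$-bundle with the section $\tau/p$. Both $\nabla_\partial s_1$ and $\partial(\tau/p)$ are units. A flat $\bP^1$-bundle with a section whose derivative is a unit is trivialized by the $2$-jet of that section. So the isomorphism is integral, and $H_1$ is trivial at the generic point of $Z$. The same argument applies to the other branch.
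\end{proof}

\section{The proof of Theorem \ref{thm:FM}}\label{sec:FM}

\subsection{Counting the leaves}

\begin{prop}\label{prop:count}
For large $p$ there are supersingular points $x_1,x_2$ with $j(x_1)\neq j(x_2)$, and an index $i$, such that $Z_i(x_1)$ and $Z_i(x_2)$ have the same Zariski closure in $M_2\otimes k$.
\end{prop}

\begin{proof}
The map $j$ takes at least $c_1p$ values on the supersingular points, where $c_1>0$ does not depend on $p$. It suffices to show that, for one $i$, all the $Z_i(x)$ lie on fewer than $c_1p$ irreducible curves.

We may assume that $H_1$ is trivial as a bundle and that $\cF_i$ is generated by a vector field $\partial_i$. Let $\psi$ be the $p$-curvature of $H_1$. The entries of $\partial_2\wedge\partial_2^p$ and of $\psi(\partial_1)$ are polynomials of degree $O(p)$ in fixed affine coordinates. So a nonzero entry has a divisor of degree at most $c_2p$. Neither constant changes when $\Sigma$ is localized.

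Suppose first that $\partial_2\wedge\partial_2^p\neq0$. This expression vanishes on every leaf of $\cF_2$. So the $Z_2(x)$ lie on invariant algebraic curves of total degree at most $c_2p$. At most $c_1p/2$ of these have degree greater than $2c_2/c_1$. Since $p$ is large, $\cF_2$ has no rational first integral over $\C$. By Jouanolou's theorem \cite{J} it has only finitely many invariant curves over $\C$. Invariant curves of degree at most $2c_2/c_1$ form a constructible subset of a Hilbert scheme of finite type. After localizing $\Sigma$, their number modulo $p$ is thus bounded independently of $p$. So there are at most $c_1p/2+O(1)$ curves in all.

Suppose now that $\partial_2\wedge\partial_2^p=0$. Then $\psi(\partial_2)=\nabla_{\partial_2}^p-\nabla_{\partial_2^p}$ preserves $s_1$. At an ordinary point of $B_2$ the $p$-curvature along $B_2$ does not preserve $s_1$, by \ref{ss:red}. Hence $\psi(\partial_1)\neq0$. This is a horizontal section of the adjoint bundle of $H_1$. If it vanishes on a curve, it therefore vanishes to order at least $p$. By Proposition \ref{prop:leaves} it vanishes on every $Z_1(x)$. So these leaves lie on at most $c_2$ curves.
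\end{proof}

\subsection{Lifting to characteristic zero}
We now pass to $M_3$. Let $R_1,R_2$ be its completed local rings at $x_1,x_2$, and let $g_1,g_2$, $R_1',R_2'$ and $\cY_1,\cY_2$ be given by Theorem \ref{thm:centre}.

Embed the function fields of the two leaves in an algebraically closed field $k'$, compatibly with the function field of their common closure. This gives a point $z\in M_3(k')$. Put $W'=W(k')$, and let $S$ be the completed local ring of $M_3\otimes W'$ at $z$. Modulo any power of $p$ the ring $R_i$ is formally \'etale over $M_3$, because local coordinates form a $p$-basis of $R_i/p$. So $R_i\to k'$ lifts to a map $R_i\to S$ over $M_3$. Let $f_i\in S$ be the image of $g_i$.

Since the leaves are reduced, $f_i$ has a nonzero linear term modulo $p$. Hence
\[
\Gamma_i=\Spec S/(f_i)\cong\Spec W'[[s,t]] .
\]
Over $\Gamma_i$ we have $\mathrm{Perf}(A)=D(\cY_i,\alpha_i)$. The closed point of $\Gamma_i$ maps to $x_i^{(1)}\in B'_3$.

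The beginning of the next proof follows Deligne \cite{De}.

\begin{lemma}\label{lem:flat}
The bundle $T_3(\cY_1)$ has no nonzero horizontal section over $\Gamma_1$.
\end{lemma}

\begin{proof}
Consider the differential of $\Gamma_1\to B'_3$ at $z$. Its kernel embeds in $H^2(\cO)$ and contains the tangent vector to the leaf. So the differential has rank one. The tangent plane of $\Gamma_1$ contains a non-isotropic vector $\xi$, and $\xi^{2d}\neq0$. The spectral sequence $H^a(\bigwedge^b\Theta)\Rightarrow HH^{a+b}$ is multiplicative, so the image of $\xi$ in $H^1(\Theta)$ also has a nonzero $2d$-th power. We can therefore choose coordinates such that the map is $(s,t)\mapsto(s,f(s,t))$ modulo $p$, and such that $q(\nabla_s\omega)\neq0$ at the origin.

Horizontal sections form a Frobenius stable submodule of the fibre at the origin, which is pure of slope one. If there is a nonzero one, then there is a horizontal $v$, not divisible by $p$, with $\varphi(v)=pv$. Modulo $p$ the kernel of $\varphi$ is given by the Hodge filtration, so $q(v,\omega)=0$. Differentiating, we see that $v$ is orthogonal to $\nabla_s\omega$ and $\nabla_t\omega$ modulo $p$. It is not a multiple of $\omega$, since $\nabla_s\omega$ is not. As $T_3$ has rank four, $\nabla_s\omega$ and $\nabla_t\omega$ are dependent modulo $\omega$. So $\partial f/\partial t=0$.

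The crystal is then pulled back from $k'[[s,t^p]]$. A horizontal section is determined by its initial value, so $v$ is a series in $s$ and $t^p$ and descends as well. Repeating the argument, we find that $f$ does not depend on $t$.

Thus $\cY_1\bmod p$ is pulled back from $k'[[s]]$. Let $w$ be a horizontal generator of the conjugate line with $w(0)=\omega(0)$. The second derivative of $q(w,\omega)$ at $s=0$ is $-q(\nabla_s\omega)\neq0$. So over $k'((s))$ the formal Brauer group \cite{AM} has height one. The class $\alpha_1-\alpha_1|_{t=0}$ is a point of this group with values in $t\,k'((s))[[t]]$, and it is killed by $p^d$. It is therefore zero. Then $\partial/\partial t$ maps to zero in $HH^2$, a contradiction.
\end{proof}

\begin{prop}\label{prop:lift}
The scheme $\Gamma_1\cap\Gamma_2$ has a point of characteristic zero.
\end{prop}

\begin{proof}
Proposition \ref{prop:M}(3) gives a horizontal line of similitudes $T_3(\cY_i)\to V$ over $\operatorname{Frac}R'_i$. It extends over $R'_i[1/p]$, because coherent modules with a connection over this ring are locally free. Pull it back to $\Gamma_i[1/p]$. There every line bundle is trivial and every unit is a constant times a square. So a flat line with a horizontal nondegenerate quadratic form has a horizontal generator. We obtain a horizontal non-isotropic section $v_i$ of $V$ on $\Gamma_i$, not divisible by $p$ and orthogonal to $\sigma$, such that $v_i^\perp\cong T_3(\cY_i)$ as flat bundles after inverting $p$.

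Suppose that the proposition fails. Write $S=W'[[s,t,f_1]]$. Then $\Gamma_2$ is given by an equation $f_1=\varepsilon$, where $\varepsilon\in W'[[s,t]]$ is a unit times a positive power of $p$. Taylor's formula identifies the flat bundles $V|_{\Gamma_1}$ and $V|_{\Gamma_2}$. Choose a generator of $\sigma$. Under this identification
\[
\langle v_1,\sigma|_{\Gamma_2}\rangle=\sum_{m\geq1}\frac{\varepsilon^m}{m!}\langle v_1,\nabla_{f_1}^m\sigma\rangle\equiv\varepsilon\,\langle v_1,\nabla_{f_1}\sigma\rangle\pmod{p\varepsilon}.
\]
The last pairing is nonzero modulo $p$. Otherwise $v_1\bmod p$ would be orthogonal to $\sigma^\perp$, and the line $\sigma$ would be horizontal on $\Gamma_1\bmod p$. So $v_1$ is not orthogonal to $\sigma|_{\Gamma_2}$, whereas $v_2$ is. The projection of $v_2$ to $v_1^\perp$ is therefore a nonzero horizontal section. This contradicts Lemma \ref{lem:flat}.
\end{proof}

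\subsection{The rank of the kernel}
Choose a point of $\Gamma_1\cap\Gamma_2$ with values in a finite extension of $W'$. Embed its fraction field in $\C$ in such a way that $B'_3$ becomes the original $B_3$. We obtain two complex fibres $Y_1,Y_2$ of $\cX$ and an equivalence
\[
\Phi:D(Y_1,\alpha_1)\to D(Y_2,\alpha_2),\qquad\Phi(G_\delta)=G_\delta\quad(\delta\in I_3).
\]
We have $j(Y_1)\neq j(Y_2)$, since this holds for the reductions.

\begin{prop}\label{prop:rank}
The kernel of $\Phi$ has nonzero rank. The associated map $\gamma$ of \ref{app:tw} can be normalized to be an isometry with $\gamma(h)=h$.
\end{prop}

\begin{proof}
By \eqref{eq:chern} we can normalize the Chern characters on both sides so that $\ch G_\delta=\kappa(G_\delta)e^{\delta/p}$. By Lemma \ref{lem:atomic}, the similitude $\phi$ of Proposition \ref{prop:tael} preserves the line spanned by each of the vectors
\[
\tilde v_\delta=\bigl(p,\ \delta,\ (\rho-D)/2p\bigr).
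\]
Their pairings $q(\delta,\delta')+D-\rho$ are all nonzero. So we can scale $\phi$ to be an isometry which fixes every $\tilde v_\delta$. It then fixes $P_3$.

The span of the $\tilde v_\delta$ contains a positive plane, since $D>\rho$. So the form is negative definite on the Hodge classes orthogonal to this span. The class $\phi\beta-\beta$ is one of them, and its square is $-2\langle\phi\beta,\beta\rangle$. If the rank were zero, we would therefore have $\phi\beta=\beta$.

In that case $\Phi^H$ preserves the filtration by degree, and $\Phi^H(\lambda\cdot y)=\bar\phi(\lambda)\cdot\Phi^H(y)$, where $\bar\phi$ is the isometry induced on $\beta^\perp/\beta=H^2$. Since the $\alpha_i$ are topologically trivial, $\Phi$ induces an isomorphism of topological $K$-groups. On the graded pieces of degrees $0$ and $2$, these groups induce the lattices $H^0(\Z)$ and $H^2(\Z)$. So $\bar\phi$ is an integral Hodge isometry fixing $h$. This contradicts $j(Y_1)\neq j(Y_2)$.

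Finally, $\phi\beta$ and $\phi^{-1}\beta$ are orthogonal to $P_3$. So the change of normalization in \ref{app:tw} does not move $P_3$, and $\gamma(h)=h$.
\end{proof}

\subsection{End of the proof}

\begin{lemma}[cf.\ \cite{To}]\label{lem:deform}
Let $(Y,h)$ be a polarized complex hyper-K\"ahler manifold. Let $F$ be a twisted perfect complex of rank $r\neq0$ of one of the following kinds:
\begin{enumerate}
\item a complex on $Y$ with $\Ext^{<0}(F,F)=0$ and $\dim\Ext^2(F,F)=1$;
\item the kernel on $Y\times Y'$ of an equivalence, where $Y'$ is hyper-K\"ahler and $\gamma(h)$ is ample.
\end{enumerate}
Regard $F$ as a complex with trivial determinant on a $\mu_{|r|}$-gerbe. Then $F$ extends over an \'etale neighbourhood of $Y$ in its polarized deformation space. In case (2), $Y'$ extends with it, and its deformation is again universal.
\end{lemma}

\begin{proof}
The gerbe extends uniquely to all deformations. Over a small extension of Artinian rings the obstruction to extending $F$ lies in $\Ext^2(F,F)$, and its trace is the obstruction for the determinant \cite{HT}. In case (1) it therefore vanishes.

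In case (2) we have $\Ext^2(F,F)=HH^2$. Since $\langle\phi\beta,\beta\rangle\neq0$, \ref{app:LLV} gives
\[
HH^2=H^2(\cO_Y)\oplus H^1(\Theta_{Y'})\oplus H^2(\cO_{Y'}).
\]
Fix an extension of $Y$. By changing the extension of $Y'$ and the extensions of the two Brauer classes, we can add an arbitrary element of this sum to the obstruction. So there is exactly one choice for which $F$ extends. Taking determinants shows that the changes of the Brauer classes are killed by $r$, so they are zero. The argument is symmetric in $Y$ and $Y'$.

The class $\kappa(F)$ is horizontal. So $\gamma(h)$ remains a Hodge class exactly when $h$ does. The polarized formal family is algebraized by Grothendieck's existence theorem and Artin approximation.
\end{proof}

Theorem \ref{thm:FM} follows from Proposition \ref{prop:rank} and case (2) of the lemma, since being an equivalence is an open condition. \qed

\subsection{Two complements}\label{ss:compl}
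By case (1) of Lemma \ref{lem:deform}, we may assume that one of the $G_\delta$ extends to a twisted bundle $G$ on the family $Y_1$, with one-dimensional $\Ext^2$ on every fibre. Its Brauer class need not remain equal to $\alpha_1$. All the Brauer classes involved are topologically trivial.

Mark the families over the universal cover of $U$ by parallel transport from $X$. Let $\bD_h$ be the component of the polarized period domain which contains the period of $X$. The period maps of $U$ are algebraic and dominant. So the periods of either family cover the complement of a locally finite union of proper analytic subsets of $\bD_h$. Call $\lambda\in\Lambda_\Q$ \emph{good} for one of the families if it is algebraic on some fibre. If the projection of $\lambda$ to $h^\perp$ is negative, then $\lambda$ is good unless the direction of this projection lies in a certain discrete set of negative directions. Outside that set, the periods of such fibres are dense in $\bD_h\cap\lambda^\perp$.

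\section{The proof of Theorem \ref{thm:isom}}\label{sec:isom}

\subsection{Algebraic isometries}
Fix a connected component of the moduli space of marked manifolds. We use the following facts from \cite{H1} and \cite{V}. Every period $z$ belongs to a manifold $X_z$ in this component. Two manifolds with the same period are related by a cycle which induces parallel transport on cohomology. The manifold $X_z$ is projective if $z$ is orthogonal to a positive rational class.

For a positive $h\in\Lambda_\Q$, let $\bD_h$ be the set of periods $z\perp h$ for which $h$ lies in the positive cone of $X_z$. It is one of the two components of the polarized period domain, and $h$ is ample at its very general point. So Theorem \ref{thm:FM} applies to every $h$.

We say that $\gamma\in O(\Lambda_\Q)$ is \emph{algebraic on} $\bD_h$ if $\gamma\bD_h=\bD_{\gamma h}$ and, for every $z\in\bD_h$, it is induced by an isomorphism between the homological motives of $X_z$ and $X_{\gamma z}$. This property is stable under composition and inversion. Write $r_\lambda$ for the reflection in $\lambda$.

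\begin{lemma}\label{lem:refl}
Let $q(\lambda)<0$. Suppose that on some fibre of the family $Y_2$ the class $\lambda$ is algebraic and $r_\lambda(h)$ is ample. Then $r_\lambda$ is algebraic on $\bD_h$.
\end{lemma}

\begin{proof}
On the corresponding fibre of $Y_1$ take a line bundle $L$ whose class is a nonzero multiple of $\gamma^{-1}\lambda$. Put $\Psi=\Phi\circ(L\otimes-)\circ\Phi^{-1}$. On $\tH$ this functor acts as a nontrivial unipotent element of the special orthogonal group of $\langle(1,0,0),\lambda,\beta\rangle$ which fixes $(1,0,0)$. By the Bruhat decomposition in $SO_3$, its kernel has nonzero rank and its associated isometry is $r_\lambda$.

By Lemma \ref{lem:deform}, $\Psi$ deforms. So for $z$ in an open subset of $\bD_h$ we have algebraic isomorphisms
\[
H^i(X_z)\to H^{4d-i}(X_{r_\lambda z}).
\]
They are given, for each $i$ separately, by the homogeneous components of the class of the kernel. Compose them with powers of $h$ for $i\leq2d$, and with powers of $r_\lambda h$ for $i>2d$. This gives algebraic isomorphisms which preserve degrees. The same construction applies to $\Psi^{-1}$, so their inverses are algebraic by the Cayley-Hamilton theorem. On $h^\perp\subset H^2$ we get a multiple of $r_\lambda$. After scaling and adding a multiple of $h^{2d-1}\times r_\lambda h$, we get $r_\lambda$ on all of $H^2$.

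These classes are flat in $z$. In a smooth family of compact K\"ahler manifolds, the locus where a flat class is the class of a cycle is locally a countable union of closed analytic subsets. So algebraicity spreads from an open set to all of $\bD_h$.
\end{proof}

\subsection{Generation by reflections}

\begin{lemma}\label{lem:stab}
Every rational isometry which fixes $h$ and preserves $\bD_h$ is algebraic on $\bD_h$.
\end{lemma}

\begin{proof}
By \ref{ss:compl} and Lemma \ref{lem:refl} this holds for the reflections in negative vectors of $h^\perp$, outside a discrete set of directions. The remaining such reflections are conjugate to these by reflections already treated.

Any isometry of $h^\perp$ is a product of reflections. It preserves $\bD_h$ if and only if the number of positive vectors used is even. The group generated by negative reflections is normal, so it remains to treat $r_xr_y$ for positive $x,y$. If the plane $\langle x,y\rangle$ is indefinite, then $r_xr_y$ is a product of two reflections in negative vectors of this plane. In general, take a positive $y'$ close to an isotropic vector which is orthogonal neither to $x$ nor to $y$. Then $\langle x,y'\rangle$ and $\langle y',y\rangle$ are indefinite, and $r_xr_y=(r_xr_{y'})(r_{y'}r_y)$.
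\end{proof}

\begin{lemma}\label{lem:trans}
If $h,h'\in\Lambda_\Q$ and $q(h)=q(h')>0$, then some isometry which is algebraic on $\bD_h$ sends $h$ to $h'$.
\end{lemma}

\begin{proof}
The assertion defines an equivalence relation on the rational points of the quadric $q=q(h)$. The real quadric is connected and its rational points are dense. So it suffices to show that every real point $\eta$ has a neighbourhood in which all rational points are equivalent.

Choose a very general period $z_0\perp\eta$ such that $\eta$ lies in the positive cone of $X_{z_0}$. Then $\eta$ is a K\"ahler class. Choose a nonzero real $\lambda_0$ orthogonal to $\eta$ and $z_0$. It is negative.

Suppose that $h_1,h_2$ are rational points close to $\eta$, and that $\lambda=h_1-h_2$ is close in direction to $\lambda_0$. Then there are small deformations of $X_{z_0}$ on which both $h_1$ and $h_2$ are of type $(1,1)$. Both classes are ample there, because the K\"ahler condition is open. If $h_2$ avoids a nowhere dense set depending on $h_1$, then by \ref{ss:compl} and the Torelli theorem one of these deformations is a fibre of the family $Y_2$ for $h_1$. Since $r_\lambda h_1=h_2$, Lemma \ref{lem:refl} shows that $h_1$ and $h_2$ are equivalent.

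For two rational points sufficiently close to $\eta$, the same $h_2$ can be used for both. So they are equivalent.
\end{proof}

Now let $X,X'$ be as in Theorem \ref{thm:isom}, and mark them in the same component. The given isometry becomes an element $f\in O(\Lambda_\Q)$. Let $h$ be ample on $X$. We have $\pm f\bD_h=\bD_{\pm fh}$ for one choice of sign. For this choice $\pm f$ is algebraic on $\bD_h$, by Lemmas \ref{lem:trans} and \ref{lem:stab}. The sign can be corrected, because the cycles were constructed in each degree separately. \qed

\section{The proof of Theorem \ref{thm:index}}\label{sec:index}

The index of $\alpha$ is the greatest common divisor of the ranks of $\alpha$-twisted perfect complexes. It is multiplicative in the primary decomposition of $\alpha$, and it depends only on the subgroup generated by $\alpha$. So we may assume that $\per(\alpha)=\ell^m$ for a large prime $\ell$. Let $T\subset\Lambda$ be the transcendental lattice of $X$. Then $\Lambda_{\Z_\ell}=\NS(X)_{\Z_\ell}\oplus T_{\Z_\ell}$, and $\alpha$ is the image of $a/\ell^m$ for some $a\in T$ which is not divisible by $\ell$.

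\subsection{The lower bound}
We use the Hodge-theoretic obstruction, as in \cite{BH}. Consider the isotropic vectors $\lambda\in T_\C$ such that $\lambda^d$ kills every Hodge class of positive degree. They form a variety defined over $\Q$. It contains $[\omega]$, so it spans $T_\C$. Choose algebraic points of this variety which span $T_\C$. For large $\ell$ they are integral at a place above $\ell$, and they span modulo that place. So for one of them, say $\lambda$, the number $q(\lambda,a)$ is a unit.

An $\alpha$-twisted complex of rank $r$ has a class in topological $K$-theory whose Chern character is $e^{a/\ell^m}(r+y)$, where $y$ is a sum of Hodge classes of positive degree. This Chern character is $\ell$-integral. Its pairing with $\lambda^d$ is $r\,\ell^{-md}q(\lambda,a)^d$ times a constant independent of $\ell$. Hence $\ell^{md}$ divides $r$.

\subsection{Twisted complexes of small rank}
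Choose a polarization $h$ of $X$ and use the notation of \ref{ss:compl}. For a twisted complex $F$ of nonzero rank with topologically trivial twist, let $b(F)\in\Lambda_\Q/\Lambda$ be $c_1/\rk$ of its topological class. It is locally constant in families, and its image in the Brauer group is the twist of $F$. Put $\rho'=\rho/p^2$.

\begin{lemma}\label{lem:small}
Let $\ell$ be large, and let $a'\in\Lambda$ be not divisible by $\ell$. Suppose that either $q(a')\equiv-\rho'\pmod{\ell^m}$, or $a'\perp h$ and $q(a')\equiv0\pmod{\ell^m}$. Then the index of $a'/\ell^m$ on $X$ divides $\ell^{md}$.
\end{lemma}

\begin{proof}
Normalize $\Phi^H$ to reverse degrees, and put $F_0=\Phi^{-1}(\cO_y)$ for a point $y$.

In the first case let $\mu$ be a good class in the coset $b(G)-b(F_0)$. On a fibre where $\mu$ is algebraic, $G$ has the Brauer class $\alpha_1$. The two gerbes can be identified so that $\ch G=\kappa(G)e^\mu$. Put $F=\Phi(G)$. By Lemma \ref{lem:atomic}, the form attached to the Mukai vector of $F$ is a constant times the $d$-th power of the pairing with
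\[
\phi\bigl(1,\ \mu,\ (q(\mu)+\rho')/2\bigr).
\]
Reading off the rank and the first Chern class, we obtain
\begin{equation}\label{eq:slope}
\rk F=C_1\,(q(\mu)+\rho')^d,\qquad b(F)=b_0+\frac{C_2\,\gamma(\mu)}{q(\mu)+\rho'} .
\end{equation}
Here $C_1,C_2\in\Q^\times$ and $b_0\in\Lambda_\Q/\Lambda$ do not depend on $\mu$. If its rank is nonzero, $F$ deforms over the polarized deformation space by Lemma \ref{lem:deform}(1).

In the second case let $\mu\in\Lambda\cap h^\perp$ be good and put $F=\Phi(L_\mu\otimes F_0)$. The Mukai vector of $L_\mu\otimes F_0$ is a multiple of $e^\mu$. So \eqref{eq:slope} holds with $0$ in place of $\rho'$. The complex $F$ is a fibre of the kernel of $\Phi\circ(L_\mu\otimes-)\circ\Phi^{-1}$, whose isometry $r_{\gamma\mu}$ fixes $h$. So $F$ deforms by Lemma \ref{lem:deform}(2).

Take $\ell$ prime to all these constants and to the denominators of $\gamma^{\pm1}$, $b_0$, $b(G)$ and $b(F_0)$. Choose $\mu$ with $\gamma\mu\equiv a'\pmod{\ell^m}$, such that $q(\mu)+\rho'$, respectively $q(\mu)$, has valuation exactly $m$. These are congruence conditions, and they can be met because $a'$ is not divisible by $\ell$. The directions of their solutions are dense, so $\mu$ can be taken to be good. Then the $\ell$-part of $\rk F$ is $\ell^{md}$, and the $\ell$-part of $b(F)$ is a unit times $a'/\ell^m$.

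This proves the bound on the generic polarized deformation of $X$. Twisted sheaves extend over discrete valuation rings, so the bound specializes to $X$.
\end{proof}

\subsection{End of the proof}
The subgroup generated by $\alpha$ does not change if $a$ is replaced by $a'=ua+x$, where $u$ is an $\ell$-adic unit and $x\in\NS(X)$. We have $q(a')=u^2q(a)+q(x)$.

If the Picard number is at least two, choose $u$ such that $\rho'+u^2q(a)$ is a unit. The unimodular lattice $\NS(X)_{\Z_\ell}$ represents every unit. So we can arrange that $q(a')\equiv-\rho'$.

Suppose that the Picard number is one. If $q(a)$ is a unit, the conic $u^2q(a)+v^2q(h)=-\rho'$ has a $\Z_\ell$-point with $u$ a unit. If $q(a)$ is not a unit and $m=1$, the second case of Lemma \ref{lem:small} applies to $a$ itself. In all these cases $\ind(\alpha)=\ell^{md}$. In the remaining case write $a=a_1+a_2$ with $a_i\in T$ and $q(a_i)$ units. This gives $\ind(\alpha)\mid\ell^{2md}$. \qed

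\section{Appendix: Twisted complexes and the Looijenga-Lunts-Verbitsky algebra}

\subsection{The extended Mukai space}\label{app:LLV}
The following facts are taken from \cite{LL} and \cite{Ta}. Let $Y$ be a projective hyper-K\"ahler manifold. Put $\tH=\Q\oplus H^2(Y,\Q)\oplus\Q$, with the quadratic form $q(\lambda)-2rs$ on triples $(r,\lambda,s)$, and put $\beta=(0,0,1)$. The Lie algebra $\g=\mathfrak{so}(\tH)$ acts on $H^\bullet(Y,\Q)$. It contains the grading operator and the cup products with classes in $H^2$. The subalgebra generated by $H^2$ is the irreducible module whose highest weight is $d$ times that of $\tH$.

Consequently the map $(1,\lambda,q(\lambda)/2)\mapsto e^\lambda$ extends to an equivariant embedding of the quadric $\widetilde Q\subset\bP\tH_\C$ by $|\cO(d)|$. It sends $\beta$ to the class of a point. Dually, for a class $v$ the function $\lambda\mapsto\int ve^{-\lambda}$ extends to a form of degree $d$ on the cone over $\widetilde Q$. We call it the form attached to $v$. It depends equivariantly on $v$, and it determines the components of $v$ in $H^0$ and $H^2$.

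Identify $HH_\bullet(Y)$ with $H^\bullet(Y,\C)$ by the Hochschild-Kostant-Rosenberg map twisted by $\wA$. Then $HH^2(Y)$ acts by the elements $\bar\omega\wedge x\in\g_\C$ with $x\in\tH^{1,1}$. Together with their dual Lefschetz operators these elements generate $\g_\C$. Under $HH^2\cong\tH^{1,1}$, the subspace $H^2(\cO)$ corresponds to $\C\beta$, and $H^2(\cO)\oplus H^1(\Theta)$ corresponds to $\beta^\perp$.

\subsection{Twisted equivalences}\label{app:tw}
Represent $\alpha\in\Br(Y)$ by a $\mu_r$-gerbe. A twisted complex $F$ then has a Chern character in the rational cohomology of the gerbe, which is that of $Y$. Another choice of the gerbe multiplies all Chern characters by $e^\lambda$ with $\lambda\in\NS(Y)_\Q$, and every $\lambda$ occurs. We call such a choice a normalization. The Mukai vector of $F$ is $\ch(F)\wA$. If $F$ has nonzero rank, the class $\kappa(F)=\ch(F)e^{-c_1(F)/\rk F}$ does not depend on the normalization.

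\begin{prop}[cf.\ \cite{Ta}, \cite{Bo}]\label{prop:tael}
Let $\Phi:D(Y_1,\alpha_1)\to D(Y_2,\alpha_2)$ be an equivalence. The map $\Phi^H$ given by the Mukai vector of its kernel conjugates $\g(Y_1)$ into $\g(Y_2)$. This isomorphism is induced by a Hodge similitude $\phi:\tH(Y_1)\to\tH(Y_2)$, unique up to a scalar, which induces the action of $\Phi$ on $HH^2$ up to a scalar.
\end{prop}

\begin{proof}
The Hochschild homology and cohomology of $(Y,\alpha)$ are $\Ext$ groups between sheaves on the diagonal of $Y\times Y$, twisted by $\alpha^{-1}\boxtimes\alpha$. This $\mu_r$-gerbe is trivialized on the diagonal, and hence on its formal neighbourhood. So the ring $HH^\bullet$ and its module $HH_\bullet$ are those of $Y$. The identification is compatible with tensor products of twisted complexes and with direct images. Since $F^{\otimes r}$ is untwisted, it takes the Hochschild class of a complex $F$ of nonzero rank to its Mukai vector. The same then holds for every $F$ by additivity. In particular $\Phi$ acts on $HH_\bullet$ as $\Phi^H$.

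By \ref{app:LLV}, $\Phi^H$ conjugates the two Lie algebras. It preserves the submodule generated by $HH_{2d}$, which is the subalgebra generated by $H^2$. So the isomorphism of Lie algebras preserves the representation $\tH$, and comes from a similitude.
\end{proof}

The rank of the kernel $\cE$ is the degree zero component of $\Phi^H(\mathrm{pt})$. It is nonzero if and only if $\langle\phi\beta,\beta\rangle\neq0$. In that case we can change the two normalizations so that $\phi$ exchanges the lines spanned by $(1,0,0)$ and $\beta$. Then $\Phi^H$ maps $H^i$ onto $H^{4d-i}$, it is given by the class $\kappa(\cE)\Td^{1/2}$, and $\phi$ restricts to a Hodge similitude
\[
\gamma:H^2(Y_1,\Q)\to H^2(Y_2,\Q).
\]

\subsection{Bundles with one obstruction}
The next lemma is a twisted form of results of Markman and Beckmann on bundles with an obstruction map of rank one \cite{Be}.

\begin{lemma}\label{lem:atomic}
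Let $G$ be a twisted vector bundle of rank $r$ on $Y$ with $\dim\Ext^2(G,G)=1$ and $\ch_2(\mathcal End\,G)=r^2(\epsilon^2-1)\Td_2$. Then
\[
\int\kappa(G)\wA\,e^\lambda=rc\,(q(\lambda)+\epsilon^2\rho)^d .
\]
If $\ch G=\kappa(G)e^b$, then the kernel of $HH^2\to\Ext^2(G,G)$ is the hyperplane orthogonal to $\bigl(1,b,(q(b)+\epsilon^2\rho)/2\bigr)$.
\end{lemma}

\begin{proof}
We may assume that $b=0$. Put $v=\kappa(G)\wA$. The projectivization of $G$ is unobstructed, so $v$ remains a Hodge class on all small deformations of $Y$. By Fujiki's theorem $\int ve^\lambda$ is a polynomial in $q(\lambda)$. So the form attached to $v$ depends only on the two outer coordinates of $\tH$.

The kernel of $HH^2\to\Ext^2(G,G)$ is a hyperplane. It kills $v$, because $\xi\cdot v$ is the trace of $\xi$ acting on $G$. For $x$ in this hyperplane, the derivative of the form along $x$ is therefore zero. It follows that the form is a multiple of the $d$-th power of a linear form which vanishes on the hyperplane. Finally, the component of $v$ in $H^4$ is $r\epsilon^2$ times that of $\wA$. Comparing the two leading coefficients with \eqref{eq:NW} determines the linear form.
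\end{proof}

\begin{thebibliography}{HMSYZ}

\bibitem[AM]{AM} M.~Artin, B.~Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'ENS 10 (1977).

\bibitem[Be]{Be} T.~Beckmann, \emph{Atomic objects on hyper-K\"ahler manifolds}, J. Algebraic Geom. 34 (2025).

\bibitem[BK1]{BK1} R.~Bezrukavnikov, D.~Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. 4 (2004).

\bibitem[BK2]{BK2} R.~Bezrukavnikov, D.~Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).

\bibitem[BKV]{BKV} E.~Bogdanova, D.~Kubrak, V.~Vologodsky, \emph{The canonical global quantization of symplectic varieties in characteristic $p$}, preprint, 2022.

\bibitem[Bo]{Bo} A.~Bottini, \emph{O'Grady's tenfolds from stable bundles on hyper-K\"ahler fourfolds}, arXiv:2411.18528.

\bibitem[BH]{BH} A.~Bottini, D.~Huybrechts, \emph{The period-index problem for hyperk\"ahler varieties: lower and upper bounds}, preprint.

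\bibitem[BL]{BL} D.~Bragg, M.~Lieblich, \emph{Twistor spaces for supersingular K3 surfaces}, preprint, 2018.

\bibitem[BNT]{BNT} P.~Bressler, R.~Nest, B.~Tsygan, \emph{Riemann-Roch theorems via deformation quantization I, II}, Adv. Math. 167 (2002).

\bibitem[Bu]{Bu} N.~Buskin, \emph{Every rational Hodge isometry between two K3 surfaces is algebraic}, J. Reine Angew. Math. 755 (2019).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).

\bibitem[De]{De} P.~Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868, 1981.

\bibitem[DWZ]{DWZ} Donovan, Wang, Zhang, \emph{D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}, preprint.

\bibitem[Ge]{Ge} E.~Getzler, \emph{Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).

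\bibitem[HS]{HS} M.~Hartlieb, S.~Shah, \emph{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}, arXiv:2608.13403.

\bibitem[HMSYZ]{HMSYZ} J.~Hotchkiss, D.~Maulik, J.~Shen, Q.~Yin, R.~Zhang, \emph{The period-index problem for hyper-K\"ahler varieties via hyperholomorphic bundles}, preprint, 2025.

\bibitem[H1]{H1} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).

\bibitem[H2]{H2} D.~Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment. Math. Helv. 94 (2019).

\bibitem[H3]{H3} D.~Huybrechts, \emph{The period-index problem for hyperk\"ahler manifolds}, preprint, 2024.

\bibitem[HT]{HT} D.~Huybrechts, R.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira-Spencer classes}, Math. Ann. 346 (2010).

\bibitem[J]{J} J.-P.~Jouanolou, \emph{Hypersurfaces solutions d'une \'equation de Pfaff analytique}, Math. Ann. 232 (1978).

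\bibitem[Kal]{Kal} D.~Kaledin, \emph{Spectral sequences for cyclic homology}, Progr. Math. 324, 2017.

\bibitem[Ka]{Ka} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).

\bibitem[LL]{LL} E.~Looijenga, V.~Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

\bibitem[LV]{LV} W.~Lowen, M.~Van den Bergh, \emph{Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. 198 (2005).

\bibitem[M]{M} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos. Math. 160 (2024).

\bibitem[NW]{NW} M.~Nieper-Wi\ss kirchen, \emph{Hirzebruch-Riemann-Roch formulae on irreducible symplectic K\"ahler manifolds}, J. Algebraic Geom. 12 (2003).

\bibitem[TV]{TV} G.~Tabuada, M.~Van den Bergh, \emph{Noncommutative motives of Azumaya algebras}, J. Inst. Math. Jussieu 14 (2015).

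\bibitem[Ta]{Ta} L.~Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).

\bibitem[To]{To} Y.~Toda, \emph{Deformations and Fourier-Mukai transforms}, J. Differential Geom. 81 (2009).

\bibitem[Toe]{Toe} B.~To\"en, \emph{Anneaux de d\'efinition des dg-alg\`ebres propres et lisses}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem[V]{V} M.~Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013).

\end{thebibliography}

\end{document}
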